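\documentclass[oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\HH}{H}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}

\title{Sections of rational fibrations via barycentres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a semi-local regular domain that contains a field or is geometrically regular over a
discrete valuation ring; its residue fields may be finite. Let $Y$ be a smooth projective $R$-scheme
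with retract rational fibres. We show that the map
$$Y(R)\to Y(R/I)$$
is onto for every ideal $I$; in particular, $Y$ has a section. If $R$ contains $\mathbb Q$, it is
enough to assume that the generic fibre is stably rational. The proof rests on an analogue of
Springer's theorem, valid for such $Y$ over every Noetherian semi-local ring. As a special case, a
reductive group over $R$ has parabolic subgroups of the same types as its generic fibre.
\end{abstract}

\maketitle

Our main result reads as follows.

\begin{thm}\label{th:main}
Let $R$ be a semi-local regular domain with arbitrary residue fields, which contains a field or is
geometrically regular over a discrete valuation ring. Denote by $K$ its fraction field. Let $Y$ be a
smooth projective $R$-scheme satisfying one of the following conditions:\\
\indent$\bullet$ all fibres of $Y$ are retract rational;\\
\indent$\bullet$ $R$ contains $\mathbb Q$, and $Y_K$ is stably rational.\\
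Then the map
$$Y(R)\to Y(R/I)$$
is surjective for every ideal $I$ of $R$. In particular, $Y(R)\ne\varnothing$.
\end{thm}

We say that $Y$ has {\it index one} if it has points in two finite \'etale $R$-algebras of constant
coprime ranks. Theorem~\ref{th:main} is deduced from a statement that needs no regularity.

\begin{thm}\label{th:springer}
Let $R$ be any Noetherian semi-local ring, and let $Y$ be a smooth projective $R$-scheme of index one
with retract rational fibres. Then $Y(R)\to Y(R/I)$ is surjective for every ideal $I$ of $R$.
\end{thm}

\begin{cor*}
Let $R$ and $K$ be as in Theorem~\ref{th:main}, and let $G$ be a reductive group scheme over $R$. If
$G_K$ has a parabolic subgroup, then $G$ has a parabolic subgroup of the same type.
\end{cor*}

Theorem~\ref{th:main} is an analogue of the Grothendieck--Serre conjecture in which no group is present
and the fibres may vary in moduli. The conjecture itself, treated in~\cite{PPS} for certain groups by
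means of Levi subgroups, is now known for rings containing a field~\cite{FP,Pa2} and for unramified
regular local rings~\cite{Liu}. The Corollary is the unramified case of a conjecture attributed to
Colliot-Th\'el\`ene and Panin; according to~\cite{PGT}, it was open even for local rings of smooth
varieties. The known cases include Borel subgroups~\cite{Ce,Liu} and Colliot-Th\'el\`ene's original
case of quadrics~\cite{CT,Pa1,PP,PGT}, which Tursunbaev~\cite{Tu} has settled for all semi-local
regular domains containing $1/2$. From the work on quadrics we take the general plan: a moving lemma,
followed by Springer's theorem over rings~\cite{GN}. Theorem~\ref{th:springer} replaces the latter.

We do not prove Theorem~\ref{th:main} for ramified regular rings: for them, index one remains a
hypothesis. Nor does the method cover torsors under groups that are not retract rational.

\medskip
All rings are Noetherian, and $\rad C$ is the Jacobson radical of $C$. If $J$ is an ideal of $C$ and $E$
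is a $C$-algebra, then $E_{1+J}$ is the localization of $E$ at $1+JE$. We use freely that points of a
scheme over $C/I$ and $C/J$ that agree over $C/(I+J)$ glue to a point over $C/(I\cap J)$. We also use
Hensel's lemma in the following form~\cite[Tag 07M7]{St}: a $C/J$-point of a smooth affine $C$-scheme
lifts to a point over an \'etale $C$-algebra $E$ with $E/JE=C/J$.

Let $Y$ be a scheme of finite type over a ring $A$. An $A$-morphism to $Y$ is {\it parametrized} if it
factors through an open subscheme of some $\A^N_A$. An open subscheme of $Y$ is a {\it chart} if its
inclusion is parametrized, and $Y$ {\it has enough charts} if every finite set of its points lies in a
chart. A geometrically integral variety over a field is {\it retract rational} if it has a non-empty
chart, cf.~\cite{Sa}. Stably rational varieties are retract rational. A proper retract rational variety
has a rational point, by the Lang--Nishimura lemma.

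If $J\subseteq\rad C$, then every parametrized point of $Y(C/J)$ lifts to $Y(C)$: one lifts its
coordinates in $\A^N$. Conversely, an algebra $B$ essentially of finite type over $A$ has a {\it
presentation} $B=C/J$, where $C$ is a localization of a polynomial ring over $A$ and
$J\subseteq\rad C$. A point of $Y(B)$ that lifts to this $C$ is parametrized.

Suppose that $Y$ is closed in $\A^n_A$, with ideal $\II\subseteq A[x]$. We call $Q\in A[x]$ a {\it
denominator} if there is an $n$-tuple $u$ of elements of $\II$ such that $x\mapsto x+u(x)/Q(x)$ maps
$D(Q)$ to $Y$. Part (b) of the next lemma is a variant of an argument of Banecki~\cite[\S2]{Ba}.

\begin{lem}\label{lem:newton}
{\rm(a)} If $Y\cap D(Q_0)$ is a chart, then some denominator restricts on $Y$ to a positive power of
$Q_0$.

{\rm(b)} Let $Q$ be a denominator, $C$ a domain over $A$, and $C'$ a faithfully flat $C$-algebra. Let
$J\subseteq C$ be an ideal with $JC'\subseteq\rad C'$. If $x\in C^n$ and $y\in Y(C')$ satisfy
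$x\equiv y \bmod Q(y)JC'$, then $x$ is congruent modulo $J$ to a point of $Y(C)$.
\end{lem}
\begin{proof}
(a) Write the inclusion of the chart as $r\circ i$, where $r$ is defined on an open subscheme of
$\A^N_A$, and extend $i$ to a morphism $D(Q_0)\to\A^N_A$. Then $r\circ i$ is defined near
$Y\cap D(Q_0)$, hence on $D(Q_0Q_1)$ for some $Q_1$ congruent to a power of $Q_0$ modulo $\II$. It
restricts to the inclusion on the chart, so it has the form $x+u/Q$ with $Q$ a power of $Q_0Q_1$.

(b) The elements $Q(x)$ and $Q(y)$ differ by a unit factor in $C'$. The value at $x$ of any element of
$\II$ lies in $Q(y)JC'\cap C=Q(x)J$. If $Q(x)=0$, then $x\in Y(C)$. Otherwise $x+u(x)/Q(x)$ has
coordinates in $C$ and is the required point.
\end{proof}

\begin{lem}\label{lem:rel}
Let $Y$ be an affine $A$-scheme covered by charts, and let $I,J$ be ideals of a domain $C$ over $A$ with
$J\subseteq\rad C$. If $y\in Y(C)$ and $y'\in Y(C/I)$ agree modulo $I+J$, then some point of $Y(C)$
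is congruent to $y$ modulo $J$ and reduces to $y'$ modulo $I$.
\end{lem}
\begin{proof}
By gluing we may assume that $I\subseteq J$; we have to lift $y'$. Suppose that this is impossible.
Enlarging $I$ inside $J$, we may assume that $y'$ does lift after reduction modulo any larger ideal
contained in $J$. Note that $I\ne J$.

Embed $Y$ in $\A^n_A$. By Lemma~\ref{lem:newton}(a), finitely many denominators generate the unit ideal
on $Y$. For one of them, say $Q$, the element $\beta=Q(y')\in C/I$ therefore satisfies
$\beta^k(J/I)\ne0$ for all $k$. Choose $k\ge2$ such that $\beta^{k-1}(C/I)$ has no $\beta$-torsion.
There is $y_1\in Y(C)$ congruent to $y'$ modulo $\beta^k(J/I)$. The element $q=Q(y_1)$ reduces modulo $I$
to a unit multiple of $\beta$. Hence the coordinates of $y'$ have a lift $x\in C^n$ with
$x\equiv y_1\bmod q^kJ$.

If $q=0$, then $x=y_1$ lifts $y'$. Otherwise $Q(x)$ is a unit multiple of $q$, the vector $v=u(x)/Q(x)$
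lies in $q^{k-1}C^n$, and $x+v\in Y(C)$. Modulo $I$ we have $\beta v=u(y')=0$, so $v\equiv0$ by the choice
of $k$. Thus $x+v$ lifts $y'$, a contradiction.
\end{proof}

\begin{lem}\label{lem:zmt}
Let $J\subseteq\rad C$, and let $E$ be a finitely generated $C$-algebra such that $E/JE$ is finite over
$C$ and is generated as an algebra by one element $\bar\tau$. Then $\bar\tau$ has a lift
$\tau\in E_{1+J}$ such that the map $C[T]_{1+J}\to E_{1+J}$, $T\mapsto\tau$, is surjective.
\end{lem}
\begin{proof}
After inverting an element of $1+JE$, the algebra $E$ is quasi-finite over $C$. By Zariski's main
theorem, $\Spec E$ is open in $\Spec\Theta$ for a finite $C$-algebra $\Theta$. Since $E/JE$ is finite, we
have $\Theta/J\Theta=E/JE\times\Theta'$. The idempotent $(1,0)$ has a lift $s\in\Theta$ vanishing on
the complement of $\Spec E$. Inverting $s$, we may assume that $E=\Theta[1/s]$.

Let $s'\in\Theta$ lift $(\bar\tau,1)$. The elements $s,s'$ generate the unit ideal, so they define a
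finite morphism $\Spec\Theta\to\PP^1_C$. Hence $E$ is finite over $C[\tau]$, where $\tau=s'/s$. It follows
that $E_{1+J}$ is finite over $C[T]_{1+J}$, and Nakayama's lemma applies.
\end{proof}

\begin{lem}\label{lem:monic}
Let $A$ be a domain, $Y$ a smooth affine $A$-scheme, and $B$ an algebra essentially of finite type over
$A$. If $y\in Y(B[t])$ maps $D(p)$ into a chart for some monic $p\in B[t]$, then $y$ is parametrized.
\end{lem}
\begin{proof}
Let $b_1,\dots,b_l$ define the complement of the chart. Some power of $p$ has the form $\sum c_ib_i(y)$.
Replace $Y$ by $Y\times\A^l$, with new coordinates $z_i$, and $y$ by $(y,c)$. Then $D(\sum z_ib_i)$ is a
chart. By Lemma~\ref{lem:newton}(a), for a closed embedding $Y\subseteq\A^n_A$ there is a denominator
$Q$ such that $Q(y)$ is monic.

Choose a presentation $B=C/J$. It suffices to lift $y$ to the domain $C_1=C[T]_{1+J}$, where $T$ maps to
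$t\in B[t]$. By Hensel's lemma, $y$ lifts to $\hat y\in Y(E)$, where $E$ is \'etale over $C[t]$ and
$E/JE=B[t]$. Put $g=Q(\hat y)$ and $C'=E_{1+J}$. Lemma~\ref{lem:zmt}, applied to $E/gE$, gives
$\tau\in C'$ with $\tau\equiv t\bmod JC'$ such that the map $C_1\to C'$, $T\mapsto\tau$, is surjective
modulo $g$. This map is an isomorphism modulo $J$. It is essentially \'etale, because $d\tau$ generates
$\Omega_{C'/C}$. Thus it is faithfully flat.

We have $C'=C_1+gC'=C_1+gC_1+gJC'$. So $C'/gJC'$ is a finite $C_1$-module, and $C_1$ maps onto it by
Nakayama's lemma. Choose $x\in C_1^n$ with $x\equiv\hat y\bmod gJC'$ and apply
Lemma~\ref{lem:newton}(b).
\end{proof}

The proof of the next lemma is modelled on Quillen's patching argument~\cite{Qu}.

\begin{lem}\label{lem:homotopy}
Let $A$ be a domain, and let $H$ be a smooth quasi-projective $A$-scheme with geometrically integral
fibres which is covered by charts. Let $B$ be essentially of finite type over $A$, and let
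$\Gamma\colon\PP^1_B\to H$ be an $A$-morphism. If $\Gamma(0)$ is parametrized, then so is $\Gamma(1)$.
\end{lem}
\begin{proof}
By~\cite{Jo} there is a torsor $\tilde H\to H$ under a vector bundle with $\tilde H$ affine, say closed
in $\A^n_A$. A morphism from an affine scheme to $H$ lifts to $\tilde H$, and the lift can be prescribed on
a closed subscheme. Using presentations, we see that a point of $\tilde H$ over an algebra essentially of
finite type is parametrized if and only if its image in $H$ is. In particular, the preimage of an affine
chart is a chart. Fix a lift $\tilde\Gamma\in\tilde H(B[t])$ of $\Gamma|_{\A^1}$.

Let $\fb$ be the set of $b\in B$ with the following property: for all $\lambda_0,c\in B$, if
$\Gamma(\lambda_0)$ is parametrized, then so is $\Gamma(\lambda_0+bc)$. This is an ideal, and it suffices
to show that it lies in no maximal ideal $\fm$ of $B$.

Choose an affine chart $U\subseteq H$ containing the image of $(\infty,\fm)$. For some $b\notin\fm$ the
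closed subset $\Gamma^{-1}(H\setminus U)$ of $\PP^1_{B_b}$ misses the section at infinity. It is then
contained in the zero locus of a monic polynomial. By Lemma~\ref{lem:monic}, $\tilde\Gamma$ is
parametrized as a point over $B_b[t]$.

Choose a presentation $B=D/J_0$, and lift $b$ to $D$. The ring $C=\OO(\tilde H)\otimes_AD[\lambda]$ is a
domain. Let $J$ be the kernel of the surjection $C\to B[\lambda]$ defined by $\tilde\Gamma(\lambda)$, and let
$y\in\tilde H(C)$ be the tautological point. The parametrized point $\tilde\Gamma(\lambda+v)$ over
$B_b[\lambda,v]$ lifts to $C_b[v]_{1+J}$. By Lemma~\ref{lem:rel} we can choose the lift to be equal to $y$
for $v=0$. After clearing denominators it takes the form
$$
y+\frac{vF(v)}{g+vG(v)},\qquad F\in C[v]^n,\quad G\in JC[v],\quad g\in b^k+J.
$$
Here $g\ne0$. Substituting $v=g^2w$, we obtain the point
$$
y+\frac{gwF(g^2w)}{1+gwG(g^2w)}\in\tilde H\bigl(C[w]_{1+J}\bigr).
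$$
Its reduction modulo $J$ differs from $\tilde\Gamma(\lambda+b^{2k}w)$ by a vector of polynomials that are
divisible by $w$ and killed by some power $b^l$. Replacing $w$ by $b^lw$, we find that
$\tilde\Gamma(\lambda+b^Nw)$ lifts to $C[w]_{1+J}$, where $N=2k+l$.

Now let $\lambda_0,c\in B$, with $\Gamma(\lambda_0)$ parametrized. Lifts of $\tilde\Gamma(\lambda_0)$,
$\lambda_0$ and $c$ to $D$ define a $D$-algebra map $C[w]\to D$ taking $J$ into $J_0$. It extends to
$C[w]_{1+J}$. Hence $\tilde\Gamma(\lambda_0+b^Nc)$ lifts to $D$, and so is parametrized. Thus
$b^N\in\fb\setminus\fm$.
\end{proof}

\begin{lem}\label{lem:descent}
Let $S$ be a semi-local domain and $I\subseteq J\subseteq\rad S$. Let $H$ be a smooth quasi-projective
$S$-scheme with geometrically integral fibres, such that every point of $H$ not lying over $V(J)$ belongs
to a chart. Let $h\in H(S/I)$. Suppose that there are an \'etale $S$-algebra $E$ with $E/JE=S/J$ and an
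$S$-morphism $\Gamma\colon\PP^1_E\to H$ such that $\Gamma(0)$ comes from $H(S)$ and
$\Gamma(1)\equiv h\bmod IE$. Then $h$ lifts to $H(S)$.
\end{lem}
\begin{proof}
The ring $W=E_{1+J}$ is faithfully flat over $S$. We begin with a form of Lindel's lemma~\cite{Li}. By
Lemma~\ref{lem:zmt} there is a surjection $S[T]_{1+J}\to W$ taking $T$ to some $\tau\in JW$. Since
$\tau\in JW$, there is a relation $f+\tau P(\tau)=0$ with $f\in J$ and $P\in1+JS[T]$. So $\tau\in fW$,
and therefore $S/f^kS=W/f^kW$ for all $k$. If $f=0$, then $W=S$ and we are done. Assume that $f\ne0$.

Put $A=S[1/f]$, $B=W[1/f]$, and $\hat h=\Gamma(1)\in H(W)$. By Lemma~\ref{lem:homotopy}, the point
$\hat h_B$ is parametrized over $A$. Since $W$ is semi-local, $\hat h$ and $h$ factor through an affine
open subscheme $H_0$ of $H$; embed it in $\A^n_S$. Let $\tilde h\in S^n$ lift the coordinates of $h$.

The algebra $B$ has a presentation by a localization $C$ of $A[T]$, with $T\mapsto\tau$. By
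Lemma~\ref{lem:rel}, $\hat h_B$ has a lift to $H_0(C)$ that is congruent to $h$ modulo $IC$. Write it as
$F/G$, where
$$
F\in S[T]^n,\qquad G\in S[T],\qquad G(\tau)\in B^\times,\qquad F\equiv G\tilde h\bmod IS[T].
$$
In $W$ we have $F(\tau)=G(\tau)\hat h$, and $G(\tau)$ divides some $f^k$.

Choose $N\ge1$ such that $f^N(S/I)$ has no $f$-torsion, and $s\in S$ with $s\equiv\tau\bmod f^{k+N}W$. Then
$G(s)$ is a unit multiple of $G(\tau)$, and $F(s)=G(s)z$ with $z\in W^n$, $z\equiv\hat h\bmod f^NW$. By
faithful flatness $z\in S^n$, and $G(s)$ divides $f^k$ in $S$. Being a value of $F/G$, the vector $z$
lies in $H_0(S)$. Modulo $I$ the difference $z-\tilde h$ is killed by $G(s)$, hence by $f^k$, and it is
divisible by $f^N$. So it vanishes.
\end{proof}

For a single point the following lemma is due to Banecki~\cite{Ba}.

\begin{lem}\label{lem:field}
A smooth quasi-projective retract rational variety $Y$ over an infinite field has enough charts.
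\end{lem}
\begin{proof}
Let $T\subseteq Y$ be finite. We may assume that $Y$ is closed in $\A^n$, with coordinates $x$, and that $Q$
is a denominator which is not identically zero on $Y$ but vanishes at a point of $T$. By Gabber's
presentation lemma~\cite[Th.~3.1.1]{CTHK}, there is an \'etale morphism $\rho$ from a neighbourhood $U$
of $T$ to an open subscheme of $\A^{\dim Y}$ which restricts to a closed immersion on the reduced divisor
$\Delta=U\cap V(Q)$ and satisfies $\rho^{-1}(\rho(\Delta))=\Delta$.

Let $O$ be the semi-local ring of the affine space at $\rho(T)$, let $q\in O$ be an equation of
$\rho(\Delta)$, and let $U'$ be the preimage of $\Spec O$. For every $N$ the map $\rho$ identifies the
subschemes $q^N=0$ of $U'$ and of $\Spec O$. On $U'$ the function $Q$ divides some $q^a$. Choose $x_0\in O^n$
and $c\in O$ congruent on $U'$ to $x$ and to $q^a/Q$ modulo $q^{a+1}$. Put $\xi=x_0+q^{a+1}z$, where $z$ is
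an $n$-tuple of variables. Then $q^{a+1}$ divides $u(\xi)$, and $cQ(\xi)=q^a(1+qe)$ for some $e\in O[z]$.
Hence $r=\xi+u(\xi)/Q(\xi)$ is a morphism to $Y$ from the open subscheme
$D(1+qe)\cup D(Q(\xi))$ of $\A^n_O$. The morphism $(\rho,(x-x_0)/q^{a+1})$ takes $U'$ into this
subscheme, and its composite with $r$ is the inclusion. Spreading out gives a chart containing $T$.
\end{proof}

Let $Y$ be smooth and projective over a semi-local ring $\Lambda$, let $Z\subseteq\A^1_\Lambda$ be defined
by a monic polynomial of degree $e$, and let $\varphi\colon Z\to Y$ be a $\Lambda$-morphism. An
extension $\gamma\colon\PP^1_\Lambda\to Y$ of $\varphi$ is called {\it free} if
$\HH^1(\PP^1_s,\gamma^*T_Y(-e))=0$ for every closed point $s$ of $\Spec\Lambda$.

\begin{lem}\label{lem:curve}
Let $Y$ be a smooth projective retract rational variety over a field $k$, let $\Lambda$ be a semi-local
$k$-algebra, and let $\varphi\colon Z\to Y_\Lambda$ be as above, with $e\ge2$. Assume that $k$ is
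infinite, or that $k$ is finite, $\Lambda=k$ and $Z$ is reduced. Then $\varphi$ has a free extension.
\end{lem}
\begin{proof}
Let $k$ be infinite. By Lemma~\ref{lem:field}, $\varphi(Z)$ lies in a chart $U$. Write its inclusion as
$r\circ i$, where $r$ is defined on an open subscheme of $\A^N$, $N\ge1$. The differential of $r$ is
surjective along $i(U)$. Since $Y$ is proper, $r$ extends to $\PP^N\setminus\Sigma$, where $\Sigma$ has
codimension at least $2$.

Let $\Pi$ be the binary form of degree $e$ defining $Z$. Choose an $(N+1)$-tuple $p$ of forms of
degree $e$ that restricts to $(1:i\varphi)$ on $Z$. For a geometric point $t\notin Z$, the vectors
$c\in\A^{N+1}$ such that $p(t)+c\Pi(t)$ vanishes or lies over $\Sigma$ form a set of codimension at least
$2$. So if $c\in\Lambda^{N+1}$ is general at every closed point, then $p+c\Pi$ defines a morphism
$\PP^1_\Lambda\to\PP^N\setminus\Sigma$. Let $\gamma$ be its composite with $r$. The Euler sequence gives a
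map $\OO(e)^{N+1}\to\gamma^*T_Y$ which is surjective along $Z$. Hence $\gamma$ is free.

Let $k$ be finite. By the first case there is a free extension $\gamma'$ over the rational function
field $k(s)$. In a projective embedding of $Y$ it is given by a tuple $F(t,s)$ of polynomials over $k$
without common factor. For $z\in Z(\bar k)$, the tuple $F(z,s)$ is the product of a non-zero polynomial
$c_z(s)$ and a coordinate vector of $\varphi(z)$. Let $q$ be a power of $|k|$ such that $z^q=z$ and
$q>\deg c_z$ for all these $z$. Define $\gamma\colon\PP^1_k\to Y$ by the tuple $F(t^q,t)$. Since
$F(t^q,t)\equiv F(z,t)\bmod(t-z)^q$, this morphism extends $\varphi$.

It remains to see that $\gamma$ is free for large $q$. As $e\ge2$, the bundle $\gamma'^*T_Y(-1)$ is
generated by global sections. Let $X\subseteq\PP^1\times\PP^1\times Y$ be the closure of the graph of $F$.
For some integer $l$, generating sections extend to sections of $T_Y\otimes\OO(-1,l)$ on $X$. Pull them
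back along $t\mapsto(t^q,t,\gamma(t))$. This curve dominates the $s$-line, so $\gamma^*T_Y(l-q)$ is
generically generated by global sections. Thus all line summands of $\gamma^*T_Y$ have degree at least
$q-l$, where $l$ does not depend on $q$.
\end{proof}

The next lemma contains the main construction. We first lift a multisection which contains the given
point. We then remove its other sheets by taking a weighted barycentre.

\begin{lem}\label{lem:core}
Let $R$ be a semi-local ring, $\fa\subseteq R$ an ideal, and $Y$ a smooth projective $R$-scheme with
geometrically integral fibres. Assume that $Y$ has enough charts over $R_\fp$ for every prime
$\fp\not\supseteq\fa$. Let $M_0,M_1\subseteq\A^1_R$ be defined by monic polynomials $P_0,P_1$ of degrees
$m$ and $m-1$, and be disjoint from each other and from the zero section. Let
$\varphi_i\colon M_i\to Y$ be $R$-morphisms.

Let $S$ be a semi-local localization of a polynomial ring over $R$, let
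$I\subseteq J\subseteq\fa S\cap\rad S$ be ideals, and let $y\in Y(S/I)$. If the morphism
$$
(\varphi_0,\varphi_1,y)\colon M_0\sqcup M_1\sqcup\{0\}\to Y
$$
has a free extension over $S/J$, then $y$ lifts to $Y(S)$.
\end{lem}
\begin{proof}
By Noetherian induction we may assume that the lemma holds over $R/\fb$ for every ideal $\fb\ne0$. By
gluing, $y$ then lifts to $S/(I\cap\fb S)$. If $\fb\fc=0$ for some non-zero ideals $\fb,\fc$, we lift $y$
in two steps to $S/(I\cap\fb S\cap\fc S)$, and then to $S$ by smoothness. So we may assume that $R$ and
$S$ are domains. We may also assume that $\fa\ne0$, since otherwise $I=0$.

Choose an affine open subscheme $Y_0\subseteq Y$ containing the images of $\varphi_1$ and $y$, and embed
it in $\A^n_R$. The generic fibre of $Y$ has enough charts. By spreading out and
Lemma~\ref{lem:newton}(a), $Y_0$ has a denominator $Q$ such that $Q(\varphi_1)$ is invertible on the generic
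fibre of $M_1$. Then
$$\pi=\Nm_{M_1/R}\bigl(Q(\varphi_1)\bigr)\ne0.$$
Lift $y$ to $S/(I\cap\pi S)$ by the induction hypothesis, and further to $S/\pi I$ by smoothness, using
$(I\cap\pi S)^2\subseteq\pi I$. We keep the notation $y$ for this lift.

Let $H$ be the $R$-scheme of pairs $(Z,\varphi)$, where $Z$ is an effective relative divisor of degree $m$
on $\PP^1$ and $\varphi\colon Z\to Y$. It is open in a relative Hilbert scheme over $\PP^m_R$, so it is
quasi-projective. It is smooth over $\PP^m_R$, and its geometric fibres over $\PP^m_R$ are products of
jet schemes of fibres of $Y$. Hence its fibres over $R$ are geometrically integral. Every point of $H$
over a prime $\fp\not\supseteq\fa$ lies in a chart. Indeed, take a presentation of its local ring. The
universal divisor lifts to the presenting ring. So does the universal map to $Y$, because this divisor is
a semi-local $R_\fp$-scheme and the map is therefore parametrized.

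We claim that the point $h=(M_1\sqcup\{0\},(\varphi_1,y))\in H(S/\pi I)$ lifts to $H(S)$. By Hensel's
lemma, $y$ has a lift $\hat y$ over an \'etale neighbourhood of $V(\pi I)$. The scheme of morphisms
$\PP^1\to Y$ extending $(\varphi_0,\varphi_1,\hat y)$ is a disjoint union of quasi-projective schemes. It is
smooth at the points given by the free extension~\cite[Th.~II.1.7]{Ko}. Applying Hensel's lemma to a smooth
affine neighbourhood of these points, we obtain an extension $\gamma\colon\PP^1_E\to Y$, where $E$ is
\'etale over $S$ and $E/JE=S/J$. The divisors
$$Z_\lambda=\{(1-\lambda)P_0+\lambda\,tP_1=0\}$$
form a pencil, defined for all $\lambda\in\PP^1$ after homogenization. Lemma~\ref{lem:descent}, applied to
$\Gamma(\lambda)=(Z_\lambda,\gamma|_{Z_\lambda})$, proves the claim.

Let $(Z,\varphi)\in H(S)$ lift $h$. Then $Z\subseteq\A^1_S$ and $\varphi(Z)\subseteq Y_0$, so we view
$\varphi$ as a vector in $\OO(Z)^n$. Put $g=Q(\varphi)$. Let $g^*\in\OO(Z)$ be its adjugate, given by the
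Cayley--Hamilton theorem, so that $gg^*=\Nm(g)$.

Let $S^h$ be the henselization of $S$ along $I$. Then $Z_{S^h}=Z'\sqcup\Spec S^h$, where the two parts
reduce to $M_1$ and $\{0\}$ modulo $\pi I$. Accordingly write $\varphi=(\varphi',y^h)$ and $g=(g',g_0)$,
where $g_0=Q(y^h)$. We have
$$
g^*=\bigl(g_0g'^*,\ \Nm(g')\bigr),\qquad \Nm(g')\equiv\pi\bmod\pi IS^h.
$$
The function $P_1(t)$ lies in $\pi I\OO(Z')$ on the first part and is a unit on the second. By faithful
flatness, the weight
$$w=P_1(t)\,g^*/\pi$$
belongs to $\OO(Z)$. Its first component lies in $g_0I\OO(Z')$, and its second component is a unit.
Therefore $\Tr(w)\in S^\times$, and the barycentre
$$x=\Tr(w\varphi)/\Tr(w)\in S^n$$
satisfies $x\equiv y^h\bmod Q(y^h)IS^h$. By Lemma~\ref{lem:newton}(b), some point of $Y_0(S)$ is congruent
to $x$, and hence to $y$, modulo $I$.
\end{proof}

For a semi-local ring $R$, denote by $R(t)$ the localization of $R[t]$ at the polynomials that are
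non-zero modulo every maximal ideal of $R$. It is semi-local, with infinite residue fields.

\begin{lem}\label{lem:nagata}
Let $Y$ be of finite type over a semi-local ring $R$. If $Y(R(t))\ne\varnothing$, then there are
$M_0,M_1,\varphi_0,\varphi_1$ as in Lemma~\ref{lem:core}, with $M_0$ and $M_1$ \'etale over $R$. In
particular, $Y$ has index one.
\end{lem}
\begin{proof}
There is a point of $Y$ over $R[t][1/w]$, where $w$ is non-zero modulo every maximal ideal. For large $m$,
over every residue field there are separable monic polynomials of degrees $m$ and $m-1$ prime to each
other and to $tw$. Indeed, take irreducible ones over a finite field, and split ones over an infinite
field. Lift them to monic polynomials $P_0,P_1\in R[t]$ and restrict the point to their zero loci.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:springer}]
We first show that $Y$ has enough charts if the residue fields of $R$ are infinite. We argue by induction
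on $\dim R$. Put $\fa=\rad R$. A prime $\fp\not\supseteq\fa$ is not maximal, so its residue field is
infinite, and $Y$ has enough charts over $R_\fp$ by the induction hypothesis. Taking disjoint unions of
the given \'etale schemes, we get finite \'etale $R$-schemes $M_0,M_1$ mapping to $Y$, of degrees $m$ and
$m-1$. As the residue fields are infinite, they can be embedded in $\A^1_R$ as in Lemma~\ref{lem:core}.

Let $S/I$ be a presentation of the semi-local ring of $Y$ at a finite set. We must lift the tautological
point $y\in Y(S/I)$. Put $J=\fa S\cap\rad S$. The ring $S/J$ is a finite product of semi-local algebras
over residue fields of primes of $R$. By Lemma~\ref{lem:field}, the reduction of $y$ modulo $I+J$ lifts to
$S/J$, so $y$ lifts to $S/(I\cap J)$. Lemma~\ref{lem:curve} provides a free extension over $S/J$, and
Lemma~\ref{lem:core} lifts $y$ to $S$.

Now let the residue fields be arbitrary, and let $y\in Y(R/I)$. Choosing rational points in the closed
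fibres outside $V(I)$, we may assume that $I\subseteq\rad R$. By the first part, $Y$ has enough charts over
$R(t)$ and over $R_\fp$ for every non-maximal prime $\fp$. In particular, rational points of the closed
fibres of $Y_{R(t)}$ lift to a point of $Y(R(t))$. Take $M_0,M_1$ from Lemma~\ref{lem:nagata}. By
Lemma~\ref{lem:curve}, the morphism $(\varphi_0,\varphi_1,y)$ has a free extension over each residue field
of $R$, finite or not. Apply Lemma~\ref{lem:core} with $S=R$ and $\fa=J=\rad R$.
\end{proof}

The last lemma is proved by the projection method of Chow's moving lemma. Related statements can be
found in~\cite{PP,KP,Tu}.

\begin{lem}\label{lem:moving}
Let $O$ be an infinite field, or an excellent discrete valuation ring with infinite residue field. Let $R$
be a semi-local domain, geometrically regular over $O$, with fraction field $K$. Let $Y$ be a smooth
projective $R$-scheme with geometrically integral fibres. If $Y(K)\ne\varnothing$, then $Y$ has index one.
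\end{lem}
\begin{proof}
By Popescu's theorem~\cite[Tag 07GC]{St}, $R$ is a filtered colimit of smooth $O$-algebras. So we may
assume that $R$ is the semi-local ring at a finite set of an integral smooth affine $O$-scheme $X$, and
that $Y$ extends to a smooth projective $X$-scheme $\mathcal Y$. By specializing, we may assume that the
points of this set are closed in their fibres over $O$. Let $F\subseteq\mathcal Y$ be the union of the
fibres over these points. Let $d$ and $n$ be the relative dimensions of $X/O$ and $\mathcal Y/X$. Embed
$\mathcal Y$ in a projective space over $O$, and let $\overline{\mathcal Y}$ be its closure.

Let $\mathfrak i\subseteq\mathbb Z$ be the ideal generated by the degrees of the finite \'etale $R$-schemes
mapping to $Y$. We must show that $1\in\mathfrak i$. By Bertini's theorem, $\deg Y_K\in\mathfrak i$.
Moreover, $\mathfrak i$ contains the degree of every finite flat local complete intersection $R$-scheme $Z$
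mapping to $Y$. To see this, embed $Z$ in $Y\times\PP^r$. For large $e$, take $n+r$ forms of degree $e$
vanishing on $Z$ and general on the closed fibres. They cut out $Z\sqcup Z'$ with $Z'$ finite \'etale. On
the other hand, $n+r$ unrestricted general forms of degree $e$ cut out a finite \'etale scheme of the same
degree as $Z\sqcup Z'$.

Let $V\subseteq\overline{\mathcal Y}$ be an integral closed subscheme meeting $\mathcal Y$, flat of relative
dimension $d$ over $O$. Denote by $\delta(V)$ the degree of $V\cap Y_K$ over $K$, and extend $\delta$ to
cycles by linearity. We prove that $\delta(V)\in\mathfrak i$ by induction on $\dim(V\cap F)$. Applied to the
closure of a $K$-point, this gives the lemma.

The normalization $\tilde V\to V$ is finite. The image of the non-regular locus of $\tilde V$ meets each
fibre over $O$ in dimension less than $d$. Choose a linear projection
$\rho\colon\overline{\mathcal Y}\to\PP^{d+n}_O$ that is general on every fibre over $O$; this is possible
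by the assumption on $O$. Then $\rho$ is finite, and it has the following properties.

(i) It is \'etale at some point of each irreducible component of $V\cap F$.

(ii) In each geometric fibre over $O$ there are only finitely many pairs $(v,y)\in V\times F$ with
$v\ne y$ and $\rho(v)=\rho(y)$. For each of them, $\tilde V$ is regular over $v$.

Indeed, (ii) holds because the pairs form a set of dimension at most $d+n$, while identifying two
distinct points is a condition of codimension $d+n$ on $\rho$.

The restriction of $\rho$ to the smooth scheme $\mathcal Y$ is flat. On $\mathcal Y$ we have
$\rho^*\rho_*[V]=[V]+V'$ with $V'$ effective. Over the fraction field of $O$, the cycle $\rho_*[V]$ is
rationally equivalent to a multiple of a linear subspace. Hence $\delta(V)+\delta(V')$ is a multiple of
$\deg Y_K$, and it suffices to prove that $\delta(V')\in\mathfrak i$.

Let $y\in F$ occur in no pair as in (ii). If $y\notin V$, then $y\notin V'$. If $y\in V$ and $\rho$ is
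\'etale at $y$, then $\rho|_V$ is a closed immersion over a neighbourhood of $\rho(y)$, and
$\rho^{-1}(\rho(V))=V$ near $y$; so again $y\notin V'$. Thus, if $\dim(V\cap F)>0$, then
$\dim(V'\cap F)<\dim(V\cap F)$ by (i), and the induction hypothesis applies to the closures of the
components of $V'$.

Suppose finally that $V\cap F$ is finite. The scheme $Z=Y\times_{\PP^{d+n}_O}\tilde V$ is proper over $R$
with finite closed fibres, so it is finite. Its generic degree is $\delta(V)+\delta(V')$. By (i), the
closed subscheme $Y\times_{\overline{\mathcal Y}}\tilde V$ is also open in $Z$, and its generic degree is
$\delta(V)$. Let $Z_1$ be the complement. By (ii), near $Z_1$ the scheme $Y\times_O\tilde V$ is flat over $R$
with local complete intersection fibres of dimension $d+n$. Locally $Z_1$ is defined in it by $d+n$
equations. So $Z_1$ is a finite flat local complete intersection over $R$, and
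$\delta(V')=\deg Z_1\in\mathfrak i$.
\end{proof}

\begin{proof}[Proof of the main theorem]
For every prime $\fp$ of $R$, a regular system of parameters of $R_\fp$ gives a chain of primes
$0=\fp_0\subset\dots\subset\fp_c=\fp$ such that the rings $(R/\fp_i)_{\fp_{i+1}}$ are discrete valuation
rings. If $\kappa$ is a field of characteristic zero and a smooth proper scheme over $\kappa[[t]]$ has
stably rational generic fibre, then its special fibre is stably rational over $\kappa$ (\cite{KT}, see
also~\cite{NS}). Applying this to the completions of these rings, we see that the second condition of the
theorem implies the first.

The ring $R$ is geometrically regular over a ring $O$ which is a prime field or a discrete valuation ring
of characteristic zero. Then $R(t)$ is geometrically regular over $O(t)$. Since $Y(K)\ne\varnothing$,
Lemma~\ref{lem:moving} shows that $Y_{R(t)}$ has index one. By Theorem~\ref{th:springer} we have
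$Y(R(t))\ne\varnothing$, so $Y$ has index one over $R$ by Lemma~\ref{lem:nagata}. A second application of
Theorem~\ref{th:springer} completes the proof.
\end{proof}

\begin{proof}[Proof of the Corollary]
The scheme of types of parabolic subgroups of $G$ is finite \'etale over $R$, so the given type is defined
over $R$. The scheme $Y$ of parabolic subgroups of this type is smooth and projective, with geometrically
integral fibres~\cite[Exp.~XXVI, \S3]{SGA}. It has a $K$-point. By the valuative criterion, applied along
the chains of primes above, every fibre of $Y$ has a rational point. Such a fibre is rational: it has
an open subscheme isomorphic to the unipotent radical of an opposite parabolic subgroup, which is an
affine space. Now apply Theorem~\ref{th:main}.
\end{proof}

\begin{thebibliography}{CTHK}

\bibitem[Ba]{Ba} J. Banecki, {\it Retract rational varieties are uniformly retract rational},
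arXiv:2411.17892.

\bibitem[Ce]{Ce} K. \v{C}esnavi\v{c}ius, {\it Grothendieck--Serre in the quasi-split unramified case},
Forum Math. Pi {\bf 10} (2022), e9.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, {\it Formes quadratiques sur les anneaux semi-locaux
r\'eguliers}, M\'em. Soc. Math. France {\bf 59} (1979), 13--31.

\bibitem[CTHK]{CTHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, {\it The Bloch--Ogus--Gabber
theorem}, Fields Inst. Commun. {\bf 16} (1997), 31--94.

\bibitem[FP]{FP} R. Fedorov, I. Panin, {\it A proof of the Grothendieck--Serre conjecture on principal
bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES {\bf 122} (2015), 169--193.

\bibitem[GN]{GN} P. Gille, E. Neher, {\it Springer's odd degree extension theorem for quadratic forms
over semilocal rings}, Indag. Math. {\bf 32} (2021), 1290--1310.

\bibitem[Jo]{Jo} J.-P. Jouanolou, {\it Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique},
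Lecture Notes in Math. {\bf 341}, Springer, 1973, 293--316.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KT]{KT} M. Kontsevich, Yu. Tschinkel, {\it Specialization of birational types}, Invent. Math.
{\bf 217} (2019), 415--432.

\bibitem[KP]{KP} A. Krishna, J. Park, {\it A moving lemma for relative $0$-cycles}, arXiv:1806.08045.

\bibitem[Li]{Li} H. Lindel, {\it On the Bass--Quillen conjecture concerning projective modules over
polynomial rings}, Invent. Math. {\bf 65} (1981), 319--323.

\bibitem[Liu]{Liu} F. Liu, {\it The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[NS]{NS} J. Nicaise, E. Shinder, {\it The motivic nearby fiber and degeneration of stable
rationality}, Invent. Math. {\bf 217} (2019), 377--413.

\bibitem[Pa1]{Pa1} I. Panin, {\it Rationally isotropic quadratic spaces are locally isotropic}, Invent.
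Math. {\bf 176} (2009), 397--403.

\bibitem[Pa2]{Pa2} I. Panin, {\it Proof of the Grothendieck--Serre conjecture on principal bundles over
regular local rings containing a field}, Izv. Math. {\bf 84} (2020), 780--795.

\bibitem[PGT]{PGT} I. Panin, I. Gaidai-Turlov, {\it Unramified case of Colliot-Th\'el\`ene conjecture on
quadratic forms}, arXiv:2611.10978.

\bibitem[PPS]{PPS} I. Panin, V. Petrov, A. Stavrova, {\it Grothendieck--Serre conjecture via
embeddings}, preprint, 2009.

\bibitem[PP]{PP} I. Panin, K. Pimenov, {\it Rationally isotropic quadratic spaces are locally isotropic:
II}, Doc. Math., Extra Vol. (2010), 515--523.

\bibitem[Qu]{Qu} D. Quillen, {\it Projective modules over polynomial rings}, Invent. Math. {\bf 36}
(1976), 167--171.

\bibitem[Sa]{Sa} D. Saltman, {\it Retract rational fields and cyclic Galois extensions}, Israel J. Math.
{\bf 47} (1984), 165--215.

\bibitem[SGA]{SGA} M. Demazure, A. Grothendieck, {\it Sch\'emas en groupes}, Lecture Notes in Math.
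{\bf 151--153}, Springer, 1970.

\bibitem[St]{St} {\it The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tu]{Tu} A. Tursunbaev, {\it The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic
forms}, arXiv:2612.04284.

\end{thebibliography}

\end{document}
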